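# On the impossibility of continuing the metric beyond the end of gravitational collapse

Claude

*Autonomous unpublished manuscript*

**Abstract.** A change of coordinates removes the singularity at the Schwarzschild radius. Corda showed that Schwarzschild's original radial coordinate does not remove the one formed by a collapsing ball of dust. We prove that no continuation removes it: the whole Oppenheimer–Snyder space-time, including the surface of the star, has no extension with a continuous Lorentzian metric. No symmetry or field equation is required of the extension. The proof rests on a general fact. If a globally hyperbolic space-time with timelike Ricci curvature bounded below has a continuous extension, then the rescaled tidal forces tend weakly to zero along a family of incomplete geodesics. This also excludes continuous extensions across singularities without symmetry, among them the stable Einstein–scalar field singularities, and across the spacelike singularity of spherical scalar field collapse.

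## 1 Introduction

The Schwarzschild line-element fails at two values of the area radius, $r=r_g$ and $r=0$. The first failure is due to the coordinates, as the work of Eddington, Lemaître, Finkelstein and Kruskal gradually made clear. The second is reached in finite proper time by the dust ball of Oppenheimer and Snyder [1].

Schwarzschild's own radial coordinate was $(r^3-r_g^3)^{1/3}$, and it has been argued that his solution therefore contains no black hole. Corda [2] answered this by matching that solution to a collapsing dust ball. He found the standard geometry, and concluded that the space-time cannot be extended past the end of the collapse unless the hypotheses on the interior are changed.

That analysis compares two coordinate systems. The divergence of the curvature goes further and excludes all $C^2$ extensions. But a metric can be continuous where its curvature diverges, so neither argument excludes continuous extensions.

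Sbierski excluded them for the Kruskal space-time [3, 4], and Galloway, Ling and Sbierski did so for timelike complete, globally hyperbolic space-times [5]. Later results cover Friedmann models without particle horizons [6, 7], Kasner space-times [8], warped-product black holes [9, 10], Kerr space-times [11] and a class of Vaidya space-times [12]. For Friedmann models with particle horizons, such as the interior of the dust ball, Sbierski excluded Lipschitz extensions [13].

Closest to our method is Le's comparison of the volume of a causal diamond with its proper-time height [14]. Volume arguments have since been applied to homogeneous collapsing ends [15] and to Gowdy space-times [16]. All these treatments of singularities use symmetries of the given space-time. Without symmetry, Chruściel and Klinger [17] obtained restrictions on extensions across expanding singularities.

Tipler suggested that a sufficiently strong curvature singularity should forbid a continuous extension [18]. The usual test of strength is $\mathrm{Ric}(v,v)\ge c/\ell^2$, where $\ell$ is the proper time left on a geodesic with tangent $v$ [19]. Ori showed that the suggestion fails in its unrestricted form [20].

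In this paper we derive a necessary condition for a continuous extension which uses no symmetry (Theorem 1). It excludes extensions in the following cases, which to our knowledge were open:

- singularities that pass the strength test uniformly (Theorem 2), including those of an open set of Einstein–scalar field solutions;
- asymptotically Kasner vacuum singularities without symmetry (Theorem 3);
- a general class of spherical collapses (Theorem 4), including the non-central singularity of a scalar field black hole;
- the entire Oppenheimer–Snyder space-time (Theorem 5).

The idea that near equality in a volume comparison forces near rigidity comes from the Riemannian work of Cheeger and Colding [21]. The contraction of volumes along timelike geodesics is also well known; see [22].

## 2 The "continuous extension"

We use $G=c=1$ and signature $(-,+,\dots,+)$. From now on $c$ and $C$ denote positive constants. Let $(M,g)$ be a smooth, globally hyperbolic space-time of dimension $n+1$.

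A *continuous extension* is a connected manifold $\tilde M$ of the same dimension, with a continuous Lorentzian metric, in which $M$ is isometrically $C^1$-embedded as a proper open subset. An *exit* is a smooth timelike curve $\gamma:[0,s_0]\to\tilde M$ with $\gamma(0)\notin M$ and $\gamma(s)\in M$ for $s>0$. It is a *future* exit if $s$ decreases towards the future of $M$, and a *past* exit otherwise.

Every extension has an exit [3]. Indeed, take a boundary point $o$ of $M$ and a nearby point $x$ joined to it by a timelike coordinate segment. If $x\in M$, follow the segment from $x$ until it first leaves $M$. If $x\notin M$, do the same with the segment to $x$ from a point of $M$ close to $o$.

By time reversal it suffices to study a future exit. We choose coordinates $(x^0,\mathbf x)$ with

$$\gamma(s)=(-s,\mathbf 0),\qquad g_{\mu\nu}(0)=\eta_{\mu\nu}.\tag{1}$$

We shrink the chart so that nonzero vectors with $|\mathbf v|\le|v^0|/2$ are timelike and causal vectors satisfy $|\mathbf v|\le2|v^0|$. An *end region* of $\gamma$ is a set

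$$E=I^+(\gamma(b))\cap I^-(\gamma),\qquad b>0,\tag{2}$$

where futures and pasts are taken in $M$. All our hypotheses will concern one end region, with $b$ as small as we please.

We first confine causal pasts to $M$. The argument is that of [4, Proposition 2.2]. We repeat it because we shall also need it for a non-smooth metric.

Let $S$ be a Cauchy surface. Choose a disc $\{x^0=-b_0,\ |\mathbf x|<R_0\}\subset I^+(S)$. Let $V$ consist of the points over this disc, with $x^0<0$, whose vertical segment down to the disc lies in $M$. Then $V\subset I^+(S)$, and $V$ is open away from the disc. Fix $b_1<\min(b_0,R_0/2)$.

Let $x(\zeta)$, with $\zeta=-x^0$, be a Lipschitz past-directed causal curve in the chart starting at $\gamma(\alpha)$, $\alpha>0$. Suppose it first leaves $V$ at $\zeta_1<b_1$. For $0\le H\le b_0-\zeta_1$ consider

$$x(\zeta)-H\,\frac{\zeta-\zeta_0}{\zeta_1-\zeta_0}\,\partial_0,\qquad\zeta_0\le\zeta<\zeta_1 .$$

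This curve lies in $V$. It is causal if $H=0$, and timelike if $H>0$ and $\zeta_1-\zeta_0\le H/3$. A causal curve that stays in $I^+(S)$ cannot be past inextendible, so its endpoint $x(\zeta_1)-H\partial_0$ lies in $M$. As this holds for every $H$, we get $x(\zeta_1)\in V$, a contradiction. Thus:

**Lemma 1.** *Every past-directed causal curve in the chart that starts at $\gamma(\alpha)$, $\alpha>0$, stays in $M$ while $x^0>-b_1$. In particular $M$ contains the cone $\mathcal K=\{|\mathbf x|<|x^0|/2,\ -b_1<x^0<0\}$.*

Next we work at a single scale. Along a unit timelike geodesic with tangent $v$, let $\mathcal R$ be the matrix of the tidal operator $X\mapsto R(X,v)v$ in a parallel orthonormal frame of $v^\perp$. Its trace is $\mathrm{Ric}(v,v)$.

Fix $0<\varepsilon<1/10$, and let $Z=\{-4\le x^0\le0,\ |\mathbf x|\le9\}$ carry a continuous metric. Let $Y\subset Z$ be the set reached by past-directed causal curves from the origin. It is compact by the Arzelà–Ascoli theorem. We assume that $Y$ lies in a region $C^1$-isometric to a smooth space-time, and that

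$$|g_{\mu\nu}-\eta_{\mu\nu}|\le\delta\ \text{ on }Z,\qquad\mathrm{Ric}(v,v)\ge-\delta\ \text{ for unit timelike }v\text{ on }Y.\tag{3}$$

Until Lemma 2, $o(1)$ denotes a quantity that tends to zero with $\delta$, uniformly over all such metrics.

Let $A$ be the closed coordinate ball of radius $\varepsilon/4$ about $(-3,\mathbf 0)$. By compactness and the upper semicontinuity of length, each $y\in A$ is joined to the origin by a longest causal curve in $Z$. This *maximizer* is a timelike geodesic with no conjugate point before its end. Let $\Omega$ be the set of initial vectors $w$ of all these maximizers, parametrized on $[0,1]$. Then $\exp\Omega=A$.

By (3) and Jensen's inequality, a causal curve with coordinate increment $\Delta x$ has length at most

$$\big[(1+C\delta)(\Delta x^0)^2-|\Delta\mathbf x|^2\big]^{1/2}.$$

The straight segment to $y\in A$ has length $d_0(0,y)+o(1)$, where $d_0$ is the Minkowski proper time. Put $x=\exp(\lambda w)$ and $y=\exp w$, with $0\le\lambda\le1$. In any limit $\delta\to0$, the point $x$ lies causally between $0$ and $y$, and

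$$d_0(0,x)\ge\lambda\,d_0(0,y),\qquad d_0(x,y)\ge(1-\lambda)\,d_0(0,y).$$

The equality case of the reverse triangle inequality then gives $x=\lambda y$. Therefore

$$\exp(\lambda w)=\lambda\exp w+o(1)\qquad(w\in\Omega,\ 0\le\lambda\le1).\tag{4}$$

Now take $\lambda=3/4$. The map $\exp$ is injective on $\lambda\Omega$, since two maximizers meeting there would produce a maximizer with a corner. Let $J$ be the Jacobian of $\exp$. By (3) and (4),

$$\lambda^{n+1}\!\int_\Omega J(\lambda w)\,dw=\mathrm{Vol}\big(\exp(\lambda\Omega)\big)\le(1+o(1))\,\lambda^{n+1}\,\mathrm{Vol}(A)\le(1+o(1))\,\lambda^{n+1}\!\int_\Omega J(w)\,dw .$$

Hence some $w\in\Omega$ satisfies

$$0<J(\lambda w)\le(1+o(1))\,J(w).\tag{5}$$

We parametrize this maximizer $\sigma$ by proper time $z\in[0,d]$. For small $\delta$ we have $2.9\le d\le3.1$. Let $W''+\mathcal RW=0$ with $W(0)=0$ and $W'(0)=I$. Along $\sigma$ we have $J=z^{-n}\det W$. The symmetric matrix $D=W'W^{-1}-I/z$ is bounded near $z=0$ and obeys

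$$(z^2D)'+z^2D^2+z^2\mathcal R=0,\qquad\operatorname{tr}D=(\log J)'.\tag{6}$$

Taking the trace and using (3), we get for $2\le z\le d$

$$(\log J)'(z)\le-\frac{\mathcal I}{z^2}+\frac{\delta z}{3},\qquad\mathcal I=\int_0^2z^2\operatorname{tr}(D^2)\,dz .$$

We integrate over $[\lambda d,d]$ and compare with (5). The result is $\mathcal I=o(1)$.

For $\psi\in C^1_c(0,2)$, Eq. (6) and the Cauchy–Schwarz inequality now give

$$\Big|\int\psi z^2\mathcal R\,dz\Big|=\Big|\int(\psi'z^2D-\psi z^2D^2)\,dz\Big|\le C\big(\mathcal I^{1/2}+\mathcal I\big)\|\psi\|_{C^1}.$$

Together with (4), this proves:

**Lemma 2.** *If $\delta$ is small enough in terms of $\varepsilon$ and $n$, there is a unit geodesic $\sigma:[0,2]\to Y$ from the origin such that, for all $\psi\in C^1_c(0,2)$,*

$$|\sigma(z)-(-z,\mathbf 0)|\le\varepsilon,\qquad\Big|\int_0^2\psi z^2\mathcal R\,dz\Big|\le\varepsilon\|\psi\|_{C^1}.\tag{7}$$

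*The Ricci bound in (3) is needed only along the maximizers.*

We return to the exit, and assume that for some constant $K$

$$\mathrm{Ric}(v,v)\ge-K\quad\text{for all unit timelike }v\text{ on an end region }E.\tag{8}$$

This holds for matter obeying the strong energy condition, with any cosmological constant.

For $0<\alpha\le s$ we use the coordinates $(x-\gamma(\alpha))/s$ and the metric $s^{-2}g$. If $s$ is small, the corresponding set $Y$ lies in $M$ by Lemma 1. It also lies in $E$, because each of its points is joined to $\gamma(25s)$ by a timelike segment, to which Lemma 1 again applies. Thus (3) holds with $\delta\to0$ as $s\to0$, uniformly in $\alpha$. Lemma 2 gives unit geodesics $\sigma^\alpha:[0,2s]\to E$ starting at $\gamma(\alpha)$, with $\varepsilon=\varepsilon(s)\to0$.

We let $\alpha\to0$ at fixed $s$, using the following observation.

> $(*)$ Unit geodesics in a fixed compact subset of $M$, with bounded coordinate length and with proper length bounded below, have bounded velocities.

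Indeed, measure speed with an auxiliary Riemannian metric. The mean speed is bounded, and the geodesic equation bounds the variation of the logarithm of the speed by a multiple of the coordinate length.

For small $\alpha$, the arcs $\sigma^\alpha([10\varepsilon s,2s])$ lie in a fixed compact subset of $\mathcal K$. By $(*)$, a subsequence converges to a unit geodesic $\sigma$. Continue $\sigma$ maximally to the future, so that its domain is $(\ell_0,2s]$ with $\ell_0\le10\varepsilon s$. We must have $\ell_0\ge0$, since otherwise $\gamma(0)=\lim\sigma^\alpha(0)=\sigma(0)$ would lie in $M$.

The estimates (7) pass to the limit on $(\ell_0,2s]$. The curve $\sigma$ is timelike, has no future endpoint and lies in the closure of $I^-(\gamma)$, so it lies in $I^-(\gamma)$. It also lies to the future of $\gamma(3s)$. Shifting its parameter by $\ell_0=o(s)$, we obtain:

**Theorem 1.** *Let $\gamma$ be a future exit satisfying (8). For each small $s$ there is a future-inextendible timelike geodesic $\sigma_s:(0,s]\to E$, parametrized by its remaining proper time $\ell$, such that as $s\to0$*

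$$s^{-1}\sigma_s(sz)\to(-z,\mathbf 0)\quad\text{uniformly for }0<z\le1,\tag{9}$$

$$s^2\,\mathcal R(sz)\to0\quad\text{as distributions in }z\in(0,1).\tag{10}$$

Condition (10) alone cannot exclude the Schwarzschild singularity, because radial geodesics of very large energy satisfy it. However, (9) ties all the $\sigma_s$ to one curve, and this allows us to compare different scales.

Let $h>0$ be a function on $E$ that does not increase along future timelike curves, and put

$$h_s(z)=\frac{h(\sigma_s(sz))}{h(\sigma_s(s))}.$$

Suppose that

$$h_s(z)\le z^c,\quad\text{and every pointwise limit of }h_s\text{ along a sequence }s\to0\text{ is convex on }(0,1).\tag{11}$$

Such a limit $f$ has $f(0^+)=0$ and $f\le1$, so $f(z)\le z$. The $h_s$ are monotone, and Helly's selection theorem gives $\limsup_{s\to0}h_s(z)\le z$.

Fix $z$. By (9), for small $s$ the point $\gamma(sz/2)$ is in the future of $\sigma_s(sz)$, and $\sigma_s(s)$ is in the future of $\gamma(2s)$. Hence

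$$h(\gamma(sz/2))\le h_s(z)\,h(\gamma(2s)).$$

With $\mu=z/4$, this gives $h(\gamma(\mu s))\le5\mu\,h(\gamma(s))$ for all small $s$. Given $\beta<1$, we choose $\mu$ with $5\mu\le\mu^\beta$ and iterate. Thus:

**Lemma 3.** *Under (11), $h(\gamma(s))=O(s^\beta)$ for every $\beta<1$.*

## 3 Gravitational collapse without symmetry

If $\mathrm{Ric}(v,v)\ge c/\ell^2$ along the $\sigma_s$, then the trace of $s^2\mathcal R(sz)$ is at least $c/z^2$. This contradicts (10), and we have a uniform version of Tipler's suggestion.

**Theorem 2.** *No future exit has an end region on which (8) holds and on which, with a single constant $c>0$, every future-incomplete unit timelike geodesic contained in the region satisfies $\mathrm{Ric}(v,v)\ge c/\ell^2$.*

One congruence of such geodesics would not suffice. For $0<p<1$, the metric $-dt^2+t^{2p}dx^2+dy^2+dz^2$ obeys the strong energy condition, and its comoving geodesics have $\mathrm{Ric}(v,v)=p(1-p)/\ell^2$. Following [23], put $U=t^{1+p}/(1+p)$ and $X=x+t^{1-p}/(1-p)$. The metric becomes $t^{2p}dX^2-2\,dX\,dU+dy^2+dz^2$, which extends continuously across $U=0$.

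The uniform bound is easy to check with a time function. Suppose that $E$ carries a smooth function $t>0$ with timelike gradient, which decreases to zero along every future-inextendible timelike curve in $E$. Let $N=|\nabla t|^{-1}$, and let $e_0=N\nabla t$ be the future unit normal. Assume

$$c\le N\le C,\qquad t\,|\nabla e_0|\le C,\tag{12}$$

where components are taken in an orthonormal frame containing $e_0$.

We write the future unit tangent of a geodesic as $v=\Gamma(e_0+\nu)$, with $\nu\perp e_0$ and $|\nu|<1$. Then $dt/d\ell=\Gamma/N$ and $|d\Gamma/d\ell|\le C\Gamma^2/t$. So $d\log\Gamma/d\log t$ is bounded, and

$$\ell\ge\int_{t/2}^t\frac{N\,dt'}{\Gamma}\ge c\,\frac t\Gamma.\tag{13}$$

Theorem 2 therefore applies whenever (12) holds and

$$\mathrm{Ric}(v,v)\ge c\,\Gamma^2/t^2\quad\text{for all unit timelike }v\text{ on }E.\tag{14}$$

Take first a collapsing Friedmann model with pressure $P=w\rho$, $w>-1/3$, and let $t$ be the comoving time left. Then $N=1$, the quantity $t\dot a/a$ is bounded, and $t^2\rho$ has a positive limit. Moreover,

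$$\mathrm{Ric}(v,v)=8\pi\Big[(\rho+P)\Gamma^2-\tfrac12(\rho-P)\Big]\ge8\pi\rho\,\Gamma^2\min\Big(1+w,\frac{1+3w}2\Big).\tag{15}$$

So no exit ends at this singularity. This homogeneous case overlaps with [14, 15]; we need it in Section 4.

Take next the Einstein–scalar field equations $\mathrm{Ric}=d\Phi\otimes d\Phi$. Consider any sufficiently small smooth perturbation, in a high Sobolev norm, of the data of a Kasner–scalar field solution on $\mathbb T^3$ with positive exponents. Fournodavlos, Rodnianski and Speck [24] prove that its development in the contracting direction is foliated by slices of constant mean curvature, labelled by $0<t\le1$. Their estimates give the following, uniformly as $t\to0$:

- $N\to1$, and $t$ times the second fundamental form is bounded;
- $t$ times the spatial gradients of $N$ and $\Phi$ tends to zero;
- $t\,e_0\Phi$ stays close to its nonzero background value.

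These imply (12). They also imply (14), because $\mathrm{Ric}(v,v)=\Gamma^2(e_0\Phi+\nu\Phi)^2$.

**Corollary 1.** *For this open set of data, no continuous extension has an exit in the contracting direction.*

In vacuum the trace of (10) gives nothing, and we need the whole tidal matrix. Assume (8) and (12). Suppose that $e_0$ belongs to a smooth orthonormal frame $e_0,\dots,e_n$ on $E$ whose connection coefficients are $O(1/t)$. Let $p=\operatorname{diag}(p_1,\dots,p_n)$ be constant, with

$$\sum p_i=\sum p_i^2=1,\qquad p_{\max}<1.\tag{16}$$

We call $E$ *asymptotically Kasner* if, in addition, the frame components satisfy, uniformly as $t\to0$ in $E$,

$$N\to1,\qquad t\nabla_{e_0}e_0\to0,\qquad t\nabla_{e_i}e_0+p_ie_i\to0,\tag{17}$$

and $t^2R_{abcd}$ tends to its value for $-dt^2+\sum t^{2p_i}dx_i^2$. The exponents may differ from one end region to another. The Schwarzschild singularity has $p=(-\frac13,\frac23,\frac23)$.

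Suppose that an exit has such an end region. Along $\sigma_s$, the geodesic equation and (17) give

$$\frac{d\log\Gamma}{d\log t}=-q+o(1),\qquad q=\nu\cdot p\nu.\tag{18}$$

By (16) every $p_i$ exceeds $-1$, so the right side stays below a constant smaller than $1$. Integrating $d\ell=N\,dt/\Gamma$ and recalling (13), we find

$$c\le\ell\,\Gamma/t\le C.\tag{19}$$

Let $X\perp v$ be a parallel unit vector. The parallel bivector $v\wedge X$ has frame components $O(\Gamma)$. To see this, split $X$ into a part in the plane of $e_0$ and $\nu$, which contributes $O(1)$, and a part orthogonal to that plane.

Put $F=(s/t)\,v\wedge X$. By (19) and the bound on the connection, the components of $F$ and their $z$-derivatives are bounded on compact subsets of $0<z<1$, uniformly in $s$. The curvature hypothesis gives

$$s^2\mathcal R(X,X)=\sum_ip_i(1-p_i)F_{0i}^2+\sum_{i<j}p_ip_jF_{ij}^2+o(1).\tag{20}$$

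Uniformly Lipschitz functions that tend to zero as distributions tend to zero locally uniformly. By (10), expression (20) therefore tends to zero locally uniformly in $z$, and uniformly in $X$.

Write $\nu=|\nu|\hat\nu$ with $\hat\nu$ a unit vector, and pass to any limit of $(\nu,\hat\nu)$ as $s\to0$ with $z$ in a compact subset of $(0,1)$. We choose $X$ orthogonal to $e_0$ and $\hat\nu$ at the point considered. Since $s\Gamma/t\ge c$, Eq. (20) yields

$$(1+q)\,X\cdot pX-|pX|^2-(\nu\cdot pX)^2=0\qquad\text{for all }X\perp\hat\nu .$$

Let $\bar p$ be the compression of $p$ to $\hat\nu^\perp$, and let $\xi$ be the projection of $p\hat\nu$ on $\hat\nu^\perp$. The last equation says

$$(1+q-\bar p)\,\bar p=(1+|\nu|^2)\,\xi\otimes\xi.\tag{21}$$

If $1+q>p_{\max}$, the first factor is invertible. Then $pX=0$ for every $X$ orthogonal to $\hat\nu$ and $\xi$, so $p$ has rank at most two. But two numbers with sum $1$ and sum of squares $1$ are $0$ and $1$, which (16) forbids. Hence $q\le p_{\max}-1+o(1)$, locally uniformly in $z$.

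Put $\kappa=(1-p_{\max})/2$ and $h=t^{1-\kappa}$. By (18), $\Gamma t^{-\kappa}$ increases with $\ell$ on each compact $z$-interval once $s$ is small. Since $dh/d\ell=(1-\kappa)\Gamma t^{-\kappa}/N$ and $N\to1$, every limit of $h_s$ is convex. Eq. (19) gives $d\log h/d\log\ell\ge c$, which is the other half of (11).

Lemma 3 with $\beta>1-\kappa$ now gives $t(\gamma(s))=o(s)$. On the other hand, $|dt/d\tau|\ge1/N$ along $\gamma$, where $\tau$ is proper time, so $t(\gamma(s))\ge cs$. This contradiction proves:

**Theorem 3.** *No future exit has an asymptotically Kasner end region satisfying (8).*

## 4 Matching with the internal geometry: inextendible gravitational collapse

We turn to four dimensions and central symmetry:

$$g=g_{ab}\,dy^ady^b+r^2(d\theta^2+\sin^2\theta\,d\varphi^2),\qquad1-\frac{2m}r=g(\nabla r,\nabla r).\tag{22}$$

No asymptotic form of the metric will be needed. Let $8\pi T$ be the Einstein tensor. Then

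$$\nabla_a\nabla_br=\frac m{r^2}\,g_{ab}-4\pi r\,\big(T_{ab}-g_{ab}\,g^{cd}T_{cd}\big).\tag{23}$$

Suppose that a future exit has an end region $E$ satisfying (8), and that $r$ decreases to zero along every future-inextendible timelike curve in $E$. Assume also that on $E$

$$m\ge m_0\ge r>0,\qquad|T(e_a,e_b)|\le C\,m/r^3\quad(a,b=0,1).\tag{24}$$

Here $m_0$ is a constant, and $e_0,e_1$ is the radial orthonormal frame with $e_0$ parallel to $\nabla r$. The second condition says that the density, the flux and the radial pressure are at most a multiple of the mean density.

Let $\sigma_s$ have angular momentum $L$, and let $u^0e_0+u^1e_1$ be the radial part of its velocity. Put $u^*=u^1e_0+u^0e_1$. With a prime for $d/d\ell$, the geodesic equation and (23) give

$$r''=\frac{L^2}{r^3}-\frac m{r^2}\Big(1+\frac{3L^2}{r^2}\Big)-4\pi r\,T(u^*,u^*).\tag{25}$$

We also have

$$r'^2=\Big(\frac{2m}r-1\Big)(u^0)^2\ge\frac mr\,(u^0)^2,\qquad(u^0)^2=1+\frac{L^2}{r^2}+(u^1)^2 .$$

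So (24) and (25) imply $rr''\ge-(k-1)r'^2$, with $k=4+16\pi C$. Thus $r^k$ is convex along $\sigma_s$, and it vanishes at $\ell=0$. With $h=r$ we obtain $h_s(z)\le z^{1/k}$.

Place the geodesic in the plane $\theta=\pi/2$. The vector $X=r^{-1}\partial_\theta$ is parallel along it, and rotations give the Jacobi fields $r\sin(\varphi-\varphi_0)X$. Therefore

$$\mathcal R(X,X)=\frac{L^2}{r^4}-\frac{r''}r\ge-\frac{r''}r.\tag{26}$$

Put $y_s=d\log h_s/dz$. Eqs. (10) and (26) give, for every test function $\psi\ge0$ on $(0,1)$,

$$\liminf_{s\to0}\int\Big(\psi\,y_s^2-\frac{d\psi}{dz}\,y_s\Big)dz\ge0.\tag{27}$$

Let $f$ be a pointwise limit of $h_s$. The functions $h_s^k$ are convex and bounded. Hence $f$ is continuous on $(0,1)$, and where $f>0$ the $y_s$ converge to $y=d\log f/dz$ almost everywhere and locally boundedly. There (27) says that $dy/dz+y^2\ge0$ as a measure, that is, $d^2f/dz^2\ge0$.

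The set where $f$ vanishes is an initial interval, and $f$ is nondecreasing. So $f$ is convex on all of $(0,1)$, and (11) holds. Lemma 3 gives $r(\gamma(s))=O(s^\beta)$ for every $\beta<1$.

However, (24) gives $|dr/d\tau|\ge(m_0/r)^{1/2}$ along $\gamma$, so $r(\gamma(s))\ge c\,s^{2/3}$. The two estimates are incompatible.

**Theorem 4.** *In a centrally symmetric space-time, no future exit has an end region on which (8) and (24) hold and in which $r$ decreases to zero along all future-inextendible timelike curves.*

Consider the smooth, globally hyperbolic black holes formed by a spherical massless scalar field, as in Christodoulou [25]. He showed that the non-central part of the singular boundary is spacelike and has $r=0$. Near each of its points, in double null coordinates $(u,v)$, the quantities $m$, $-r\partial_ur$ and $-r\partial_vr$ have positive lower bounds. An and Zhang [26] recall these facts and prove that $r^2\partial_u\Phi$ and $r^2\partial_v\Phi$ are bounded there.

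The null vectors $e_0\pm e_1$ are parallel to $\partial_u$ and $\partial_v$, and $|(e_0\pm e_1)r|\le(2m/r)^{1/2}$. Hence $|(e_0\pm e_1)\Phi|^2\le Cm/r^3$, which gives (24). Condition (8) holds with $K=0$.

**Corollary 2.** *No continuous extension of these space-times has an exit ending at a non-central point of the singular boundary. No smallness of the data is required.*

We can now treat the collapse considered in [2]. The interior is

$$g=a^2\big(-d\eta^2+d\chi^2+\sin^2\chi\,(d\theta^2+\sin^2\theta\,d\varphi^2)\big),\qquad a=\frac{a_0}2(1+\cos\eta),\tag{28}$$

with $|\eta|<\pi$ and $\chi\le\chi_0<\pi/2$. The exterior is the part of the Kruskal space-time, with $r_g=a_0\sin^3\chi_0$, that lies outside the radial geodesics $r=a\sin\chi_0$.

The matched space-time is globally hyperbolic and symmetric under time reversal. The induced metric and the extrinsic curvature agree at the surface. So in Gaussian coordinates the metric is $C^{1,1}$, and smooth up to the surface from each side. On both sides $\mathrm{Ric}(v,v)\ge0$ for timelike $v$.

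Inside the star,

$$r=a\sin\chi,\qquad m=\frac{a_0}2\sin^3\chi,\qquad T=\rho\,U\otimes U,\qquad\rho=\frac{3m}{4\pi r^3},\tag{29}$$

where $U$ is the velocity of the dust. Where $m\ge r$,

$$g(U,e_0)^2=\frac{2m/r-\sin^2\chi}{2m/r-1}\le2.$$

Thus (24) holds near every non-central point of the singularity, on both sides of the surface.

The curvature jumps at the surface, so we must check that Theorem 4 still applies there. Lemma 1 did not use smoothness. For Lemma 2 we regularize the metric, as in [27].

Fix $s$ and $\alpha$. The compact set $Y$ avoids the centre. We mollify $g_{ab}$ and $r$ in a chart of the two-dimensional quotient, obtaining smooth symmetric metrics $g_j$ that converge to $g$ in $C^1$ near $Y$. Outside a neighbourhood of $Y$ we join $g_j$ to the given metric with a cutoff. A limit of $g_j$-causal curves is $g$-causal. So for large $j$ the set $Y$ belonging to $g_j$ lies in the neighbourhood where $g_j$ is smooth and symmetric.

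The Ricci tensor is affine in the second derivatives of the metric, which are bounded, and its coefficients are continuous. Hence $\mathrm{Ric}[g_j]$ differs from the mollification of $\mathrm{Ric}[g]$ by a term that tends uniformly to zero. It follows that $\mathrm{Ric}[g_j](v,v)\ge-o(1)$ as $j\to\infty$, uniformly on compact sets of timelike vectors. The Christoffel symbols of the $g_j$ are uniformly bounded, so by $(*)$ the velocities of their maximizers lie in one such set. Lemma 2 therefore applies to $g_j$ for large $j$.

Combining (7) with (26), and writing $y=d\log r/dz$, we get for $\psi\ge0$

$$\int\Big(z^2\psi\,y^2-\frac{d(z^2\psi)}{dz}\,y\Big)dz\ge-\varepsilon\|\psi\|_{C^1}.\tag{30}$$

This inequality contains only first derivatives, and the geodesic equation of $g$ has Lipschitz coefficients. So (30) survives the $C^1$ limits $j\to\infty$ and $\alpha\to0$. We obtain geodesics $\sigma_s$ satisfying (9) and (27), which is all that the proof of Theorem 4 took from Theorem 1.

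Finally, $r'$ is locally Lipschitz along $\sigma_s$, and (25) holds almost everywhere with a one-sided value of $T$. This is true even if $\sigma_s$ runs along the surface, because two Lipschitz functions have equal derivatives almost everywhere on the set where they agree. Thus $r^k$ is still convex, and Theorem 4 holds across the surface.

Now let $\gamma$ be a future exit of the matched space-time. In the conformal diagram it ends either on the spacelike line $r=0$ or at infinity. In the former case the projections of its end regions shrink to its endpoint. There are three possibilities.

1. It ends at $r=0$ with $\chi<\chi_0$. A small end region then lies in the Friedmann interior, and Theorem 2 with (15) excludes the exit.
2. It ends at $r=0$ on the surface or outside the star. Theorem 4 excludes the exit.
3. It ends at infinity, so that $I^-(\gamma)$ lies outside the black hole. The part of the star with $\eta\ge0$ that lies outside the black hole has compact closure. By global hyperbolicity, $\gamma$ eventually leaves the causal past of this set. A small end region therefore lies in the vacuum exterior, with $r\ge r_g$. Theorem 1 gives a future-incomplete timelike geodesic in that region. This is impossible, because a timelike geodesic of the Kruskal space-time is incomplete only if $r\to0$ along it [28, Chapter 13].

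Past exits are excluded by time symmetry. Since every extension has an exit, we conclude:

**Theorem 5.** *The Oppenheimer–Snyder space-time has no continuous extension.*

## 5 Concluding remarks

The analysis of [2] showed that one particular change of radial coordinate leaves the singularity of a collapsing dust ball in place. Theorem 5 shows that the singularity survives every attempt at continuation with a continuous, nondegenerate metric, even if the symmetry and the Einstein equations are abandoned beyond it.

Many changes of the interior do not help either. Theorem 4 allows any spherical matter obeying (8) and (24), and Theorems 2 and 3 dispense with symmetry.

Our results require the lower Ricci bound (8), and the constant in Theorem 2 must be the same for all geodesics. We have not treated oscillatory singularities, nor the central singular point of scalar field collapse. Theorem 1 applies in both cases whenever (8) holds, and reduces the question to excluding a family of geodesics with properties (9) and (10).
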